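# A Complete Asymptotic Measure of Tripartite Pure State Entanglement

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify all finite-dimensional pure states of three parties up to asymptotically reversible local operations and classical communication (LOCC). Three simple reductions are reversible: separating a tensor product, separating a superposition whose terms all three parties can distinguish, and extracting bipartite entanglement conditioned on a label that two parties share. Call an entangled state irreducible if none of them applies. We prove that every state is asymptotically equivalent to exactly one combination of Einstein-Podolsky-Rosen (EPR) pairs, Greenberger-Horne-Zeilinger (GHZ) states and irreducible states. This identifies the tripartite minimal reversible entanglement generating set and shows that its entanglement coefficients are unique, additive and complete. Neither pure catalysts nor sublinear quantum communication changes the classification. In particular, any two three-qubit states that are asymptotically equivalent are already equivalent under local unitaries.

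## I. Introduction

Pure-state entanglement between two parties comes, asymptotically, in only one kind. Many copies of any such state can be converted by LOCC into EPR pairs,
$$|00\rangle+|11\rangle,$$
and back again with negligible loss [2]. With three parties, Alice, Bob and Claire, there are three places to put an EPR pair, and there is also the GHZ state
$$|000\rangle+|111\rangle .$$

Bennett, Popescu, Rohrlich, Smolin and Thapliyal [1] proposed measuring multipartite entanglement against a minimal reversible entanglement generating set (MREGS). This is a smallest set of states from which all others can be made in an asymptotically reversible way. The amounts required are the entanglement coefficients. They classified the Schmidt-decomposable states and bounded the size of an MREGS from below. They left open what the tripartite MREGS is, and whether its coefficients are unique.

Later work found obstructions. GHZ states are not equivalent to any combination of EPR pairs [3], and these four states together do not suffice [4]. Very recently Gu, Wang and Qiu [5] and Douglas and Mghirbi [6] proved that no finite set suffices: $k$ states reversibly generate at most $k$ members of a certain one-parameter family of three-qubit states. These are the closest earlier results. They do not identify a generating set or decide when two general states are equivalent. Vrana [7] expressed conversion rates through the set of all additive, asymptotically continuous measures, but that set is not known explicitly.

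Here we give the full classification for three parties, with no assumption of genericity, rank or dimension. Section II defines the irreducible states and develops the tools. Section III shows that a reversible transformation between products of irreducible states can be replaced by one that only rearranges tensor factors and changes phases, and deduces the classification.

## II. Reducibilities, Overlaps and Local Correlations

All spaces are finite-dimensional. We identify states related by local isometries, and take each party's space to be the support of its marginal.

The number $n$ tends to infinity along a sequence, and we pass to subsequences freely. A *block* is a tensor product of $O(n)$ states from a fixed finite list. Its factors are *sites*. Implied constants depend only on the list. A quantity is *large* if its modulus is at least $2^{-o(n)}$. A *contraction* is an operator of norm at most one.

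For finite formal sums $r=\sum r_\psi\psi$ with $r_\psi\ge0$, write $r\leadsto r'$ if LOCC converts a block with $nr_\psi+o(n)$ copies of each $\psi$ into a block with $nr'_\psi+o(n)$ copies, with fidelity tending to one. The input may include $o(n)$ GHZ states, so this allows sublinear quantum communication. We write $\approx$ for ordinary asymptotic equivalence, without such assistance.

### A. Reversible reductions and irreducible states

**Lemma 1:** The following equivalences hold, for any ordering of the parties.

(a) If $\psi=\psi_1\otimes\psi_2$ with both factors entangled, then $\psi\approx\psi_1+\psi_2$.

(b) If $\psi=\sum_l\sqrt{p_l}\,|lll\rangle\otimes\psi_l$ with at least two terms, then $\psi\approx H(p)\,\mathrm{GHZ}+\sum_lp_l\psi_l$.

(c) If $\psi=\sum_l\sqrt{p_l}\,|ll\rangle^{AB}\otimes\omega_l^{AB}\otimes\psi_l^{ABC}$ with some $\omega_l$ entangled, then
$$\psi\approx\Big(\sum_lp_lS_A(\omega_l)\Big)\mathrm{EPR}^{AB}+\psi',\qquad \psi'=\sum_l\sqrt{p_l}\,|ll\rangle^{AB}\otimes\psi_l .$$

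The idea of (b) is due to Vidal, Dür and Cirac [8]. The form in (c) is a decomposition of Koashi–Imoto type [9].

**Proof:** Part (a) is immediate. For (b), the parties measure the type of the label string and sort their registers coherently according to the string. This leaves $np_l+o(n)$ copies of each $\psi_l$ and a uniform Schmidt-decomposable state worth $nH(p)-o(n)$ GHZ states.

Conversely, they dilute GHZ states into $(\sum\sqrt{p_l}|lll\rangle)^{\otimes n}$ [1]. Controlled on the string, they move $\lfloor n(p_l-\delta)\rfloor$ supplied copies of $\psi_l$ into the first positions labelled $l$. For typical strings, $O(\delta n)$ positions remain. Alice prepares the missing states coherently and teleports the other shares, using $O(\delta n)$ more GHZ states.

For (c), Alice and Bob coherently move the first $\lfloor n(p_l-\delta)\rfloor$ copies of each $\omega_l$ into fresh registers and concentrate them. Using $O(\delta n)$ of the resulting EPR pairs, Bob teleports his halves of the remaining $\omega_l$ to Alice, who erases them unitarily using her label string. These steps can also be run backward, with dilution. Let $\delta\to0$. All these protocols work for every sufficiently large $n$. ∎

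Call an entangled state **irreducible** if it has none of the forms (a), (b), (c), and put
$$\mathcal G=\{\mathrm{EPR}^{AB},\mathrm{EPR}^{BC},\mathrm{EPR}^{CA},\mathrm{GHZ}\}\cup\{\text{irreducible states}\}.$$
The residual states in Lemma 1 have smaller total local dimension than $\psi$. So finitely many reductions turn any state into a combination of members of $\mathcal G$.

### B. Reversibility and local overlap

For blocks $\Psi,\Phi$, an *overlap* is a number $\langle\Phi|X\otimes Y\otimes Z|\Psi\rangle$ with $X,Y,Z$ local contractions. Primes will mark objects belonging to $\Phi$.

**Lemma 2:** Suppose LOCC converts $\Psi$ to $\Phi$ with fidelity tending to one, and their marginal entropies agree up to $o(n)$. Then they have a large overlap. This remains true after deleting $o(n)$ sites.

A similar truncation of singular values is used in [5].

**Proof:** Let $X_q\otimes Y_q\otimes Z_q$ be the Kraus operators. Put $a_q^2=\operatorname{tr}\rho_AX_q^\dagger X_q$, and define $b_q,c_q$ likewise. Applying the protocol to $\rho_A\otimes\rho_B\otimes\rho_C$ gives $\sum_q(a_qb_qc_q)^2\le1$.

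Fix $\delta>0$. Projecting each input space onto the marginal eigenvalues above $2^{-S-\delta n}$, where $S$ is that party's entropy, changes $\Psi$ by $o(1)$. On this subspace $X_q$ has at most $2^{S_A-3\delta n}$ singular values above $a_q2^{2\delta n}$. Project the output away from the corresponding singular vectors, and do the same for $Y_q,Z_q$. This changes $\Phi$ by $o(1)$ uniformly in $q$, because its marginals have vanishing weight on any subspace that small.

The squared amplitudes therefore still sum to $1-o(1)$. Each is at most $(a_qb_qc_q)^22^{12\delta n}$ times the maximal squared overlap. As $\delta$ is arbitrary, that overlap is large. To delete $o(n)$ sites, expand them in a product basis and keep the best of $2^{o(n)}$ terms. ∎

### C. Correlation operators and chains

For a party with marginal $\rho$, give operators the inner product $\langle a,b\rangle=\operatorname{tr}(a^\dagger\rho^{1/2}b\rho^{1/2})$. Then $\Delta a=\rho a\rho^{-1}$ is positive, $Ja=a^\dagger$ is antiunitary, and $J\Delta J=\Delta^{-1}$. Recall that if a unital $*$-algebra $N$ is $\Delta$-invariant, then so is its commutant $N^c$, and $\rho$ is a product of positive elements of $N$ and $N^c$.

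For a pure state $\alpha$ of parties $P,Q,R$, define the *correlation operator*
$$T_{PQ}\,b=\rho_P^{-1/2}\operatorname{tr}_Q[\rho_{PQ}(1\otimes b)]\,\rho_P^{-1/2}.$$
Its adjoint is $T_{QP}$. The map $\Lambda=T_{PQ}T_{QP}$ is unital and completely positive, preserves $\rho_P$, and has spectrum in $[0,1]$.

Let $\beta$ be another pure state with a party $Q$ having the same marginal. Write $\beta=(1\otimes V)|\rho_Q^{1/2}\rangle\!\rangle$, where $|\rho_Q^{1/2}\rangle\!\rangle\in Q\otimes\bar Q$ is the canonical purification and $V$ is an isometry. To *attach* $\beta$ to $\alpha$ at $Q$ means to apply the complex conjugate $\bar V$ to $Q$. Under attachment, correlation operators multiply, provided operators on conjugate spaces are identified by transposition.

The *chain* of length one is $\alpha$. To get length $k+1$, attach at $Q$ the length-$k$ chain of $\alpha$ taken in the order $Q,P,R$. Its far end becomes the second party, and all copies of $R$ together form the third. The first two parties of the chain of length $2k$ are in the state
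$$\sigma_k=(\rho\otimes\bar\rho)^{1/2}\Big(\sum_a\lambda_a^k\,a\otimes\bar a\Big)(\rho\otimes\bar\rho)^{1/2}, \tag{1}$$
where $\rho=\rho_P$ and $\{a\}$ is a Hermitian orthonormal eigenbasis of $\Lambda$ with eigenvalues $\lambda_a$.

**Lemma 3:** The fixed points of $\Lambda$ form an algebra $\bigoplus_l B(L_l)\otimes1$, and
$$\alpha=\sum_l\sqrt{p_l}\,|ll\rangle^{PQ}\otimes\omega_l^{PQ}\otimes\alpha_l,$$
where $\omega_l$ has Schmidt rank $\dim L_l$.

**Proof:** We use the structure theorem for unital completely positive maps with a faithful invariant state [9,10]. The fixed algebra has the stated form, $\rho=\bigoplus p_l\rho_l\otimes\tau_l$, and the projection onto fixed points removes off-diagonal blocks and averages the second factors against $\tau_l$. Hence
$$\sigma_k\to\bigoplus_lp_l\,|\omega_l\rangle\langle\omega_l|\otimes\tau_l\otimes\bar\tau_l,$$
with $\omega_l$ purifying $\rho_l$. Each $\sigma_k$, and so the limit, is obtained from $\rho_{PQ}$ by a channel on $Q$. Dilating that channel gives the result. ∎

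Call $\alpha$ *gapped* if $\Lambda$ fixes only the scalars. Then $\sigma_k\to\rho\otimes\bar\rho$. Otherwise, by Lemma 3, a nontrivial projector of $P$ is perfectly correlated with a projector of $Q$. In particular, $\alpha$ is gapped whenever $\rho_{PQ}$ has full rank.

Call a contraction $X$ on the first party *good* if it is part of a large overlap. Consider rules $F$ that make tripartite pure states from tripartite pure states, respect tensor products, and preserve the first party and its marginal. Such a rule is *hereditary* if every $X$ that is good for $\Psi,\Phi$ is good for $F(\Psi),F(\Phi)$. Compositions of hereditary rules are hereditary.

**Lemma 4:** Attach to $\alpha$, at its second party, its third party or both, states made from $\alpha$ by hereditary rules with that party taken first. Group the resulting parties, other than the first, into two. This rule is hereditary. In particular, chains are hereditary.

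**Proof:** Fix a contraction $W$ on all parties except $Q$. As a function of the operator $Y$ on $Q$, the overlap is
$$\langle K,Y\rangle:=\operatorname{tr}(K^\dagger\rho'^{1/2}Y\rho^{1/2}),\qquad K=\overline{V'^\dagger WV}. \tag{2}$$
We call the contraction $K$ the *effective operator* of $W$. Contractions have norm at most one in this inner product. So if $\langle K,Y\rangle$ is large, then $\langle K,K\rangle$ is large, and $K$ is good at $Q$.

By heredity, the states to be attached have a product contraction $W_1$ whose effective operator $K_1$ makes $\langle K_1,K\rangle$ large. After attachment, applying $\bar W_1$ to the new parties amounts to applying $K_1$ to $Q$. The overlap is then $\langle K,K_1\rangle$, which is large, and $X$ is unchanged. Repeat at the third party. ∎

The next lemma constructs weak correlations that still detect enough of Alice's operators. Given the states (1), let $\mathfrak h=\{a:\operatorname{tr}\rho a=0\}$. Regard the component of $\ln\sigma_k$ in $\mathfrak h\otimes\bar{\mathfrak h}$ as a matrix $M_k$. Its range $V_k\subseteq\mathfrak h$ is $J$-invariant.

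**Lemma 5:** For each finite subset of $\mathcal G$ there is a hereditary rule $F$, with Alice first, such that the states $\sigma_k$ of $F(\theta)$ have the following properties.

(a) For GHZ, $\sigma_k$ is a shared random bit. For an EPR pair, $\sigma_k=\rho\otimes\bar\rho$.

(b) For irreducible $\theta$, $\sigma_k\to\rho\otimes\bar\rho$. Let $V$ be any limit point of the $V_k$, and let $\mathcal V$ be the smallest $\Delta$-invariant space containing $V$. Then the unital algebra $N$ generated by $\mathcal V$ has a commutative commutant.

**Proof:** Let $\theta$ be irreducible. Lemma 3 shows that the fixed algebra of $T_{AB}T_{BA}$ is spanned by orthogonal projectors $P_l$, with $P_l\theta=P_l^B\theta$. Let $\mathcal D_A,\mathcal D_B$ be the algebras of operators block diagonal in the label $l$. Alice and Claire similarly share a label, with $Q_m\theta=Q^C_m\theta$. These relations give $[P_l,Q_m]\theta=0$, so $P_l$ and $Q_m$ commute.

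*A long chain.* Form the chain of $\theta$ of length $2k$, and call its third party $E$. Viewed as a space of matrices, the support of its $\sigma_k$ lies in $\mathcal D_A$. The limit of $\sigma_k$ has support $\mathcal D_A$, so equality holds for large $k$. The range of $T_{AE}$ is spanned by $\rho^{-1/2}y_1y_2^\dagger\rho^{-1/2}$ with $y_1,y_2$ in this support. It is therefore $\mathcal D_A$.

The third party's states conditioned on $l$ and $l'$ are orthogonal exactly when $P_lT(\cdot)P_{l'}=0$, where $T$ is the correlation operator of the first two parties. Since $(T_{AB}T_{BA})^k$ and $T_{AB}$ have the same range, this happens for $E$ exactly when it happens for Claire. As $\theta$ does not have the form in Lemma 1(b), $E$ cannot perfectly determine any nonconstant function of $l$.

*The rule.* Attach this chain to $\theta$ at $A$, taking $B$ first and $\bar E$ second. The correlation operator is $T_{BA}T_{AE}$, with range $T_{BA}\mathcal D_A$. Any fixed point of the associated $\Lambda$ has its norm preserved by $T_{AB}$, so it is a function of $l$. By Lemma 3 and the preceding paragraph it is constant. This state is therefore gapped. A sufficiently long even chain $\beta_B$ of it has a full-rank marginal on its first two parties, with the same correlation range. Construct $\beta_C$ in the same way, exchanging Bob and Claire.

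Let $F(\theta)$ be $\theta$ with $\beta_B$ and $\beta_C$ attached, their two far ends forming the second party. Use the same lengths for the whole finite subset. Lemma 4 gives heredity. Both attached channels have strictly positive Choi matrices, so the first two parties of $F(\theta)$ have a full-rank marginal, and $F(\theta)$ is gapped.

The range $\mathcal R$ of its correlation operator contains $T_{AB}T_{BA}\mathcal D_A$. This equals $T_{AB}\mathcal D_B$, because the two maps restrict to mutually adjoint maps between $\mathcal D_A$ and $\mathcal D_B$. It also contains the corresponding space for Claire.

Part (a) follows from the construction. Attachments of GHZ states are Cat states. For an EPR pair involving Alice, the relevant system $E$ is trivial.

*The algebra $N$ contains $\mathcal R$.* Otherwise let $\lambda>0$ be the largest eigenvalue in (1), for $F(\theta)$, whose eigenspace is not in $N$. Let $q$ project onto $N^\perp$; it commutes with $\Delta$. If we keep only the terms $\lambda_a>\lambda$ in (1), the logarithm lies in $N\otimes\bar N$ up to one-party terms. Differentiating the logarithm therefore gives
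$$\lambda^{-k}(1\otimes\bar q)M_k\longrightarrow(p_{\mathfrak h}\otimes\bar q)\,\varphi(\Delta\otimes\bar\Delta)\sum_{\lambda_a=\lambda}a\otimes\bar a .$$
Here $p_{\mathfrak h}$ projects onto $\mathfrak h$, and $\varphi(s)=\ln s/(s^{1/2}-s^{-1/2})>0$. The limit has range in $V\subseteq N$. Applying $q$ to the first factor gives $\sum qa\otimes\overline{qa}=0$, a contradiction.

*The commutant is commutative.* Since $T_{AB}\mathcal D_B\subseteq N$, the $AB$ marginal of $P_l\theta$ is $\rho^{1/2}D\rho^{1/2}$ with $D\in N\otimes B(B)$. For $a\in N^c$, the operator $\Delta^{-1/2}a$ commutes with $D$. Thus $a$ preserves the support of this marginal, and $aP_l\theta=c_lP_l\theta$ for some operator $c_l$ of Claire. Likewise, for $a_2\in N^c$, we have $a_2Q_m\theta=b_mQ_m\theta$ for some operator $b_m$ of Bob.

Both $P_l$ and $Q_m$ lie in $N$. Hence $aa_2P_lQ_m\theta=b_mc_lP_lQ_m\theta=a_2aP_lQ_m\theta$. Summing over $l,m$ gives $[a,a_2]=0$. ∎

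### D. Pinning and local phases

We first record a variant of the technique of conditioning on a few sites (cf. [11]).

**Lemma 6:** Let $x,\tilde x$ be vectors of norm at most one on $O(n)$ sites of bounded dimension. Let $R=\bigotimes R_i$, where $R_i\ge0$ acts on site $i$ of both vectors and tends to $1$ uniformly. Suppose $\langle R\rangle:=\langle x\tilde x|R|x\tilde x\rangle$ is large, and vectors $d_b$ satisfy $\sum_b\langle d_b|R|d_b\rangle\le\gamma\langle R\rangle$. Then there are products $\Pi,\tilde\Pi$ of rank-one projectors on the same $o(n)$ "pinned" sites such that $\|\Pi x\|\|\tilde\Pi\tilde x\|$ is large and
$$\sum_b\|(\Pi\otimes\tilde\Pi)d_b\|^2\le2\gamma\|\Pi x\|^2\|\tilde\Pi\tilde x\|^2 .$$

**Proof:** Choose $\eta\to0$ so slowly that $\|R_i-1\|=o(\eta)$, $\langle R\rangle\ge2^{-\eta n}$ and $\eta n\to\infty$. The identity is interior to a cone generated by finitely many rank-one product projectors. So $R_i-(1-\eta)1$ is a nonnegative combination of these, with coefficients $O(\eta)$.

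Expanding gives $R=\sum_Hw_H\Pi_H\otimes\tilde\Pi_H$ with $\sum_Hw_H2^{|H|}\le2^{O(\eta n)}$, where $|H|$ counts pinned sites. Choose $H$ with probability proportional to $w_H\|\Pi_Hx\|^2\|\tilde\Pi_H\tilde x\|^2$. With probability tending to one, $|H|\le\sqrt\eta\,n$ and the product of squared norms exceeds $2^{-\sqrt\eta\,n}$. By Markov's inequality, the displayed bound holds with probability at least one half. ∎

For a complex array $t$ on three finite alphabets, let
$$\beta(t)=\max_{|f|,|g|,|h|\le1}\Big|\sum t(x,y,z)f(x)g(y)h(z)\Big| .$$

**Lemma 7:** Given $\delta>0$ and a bound on the alphabets, there is $\gamma>0$ such that $\beta(t_1\otimes\cdots\otimes t_n)\le2^{-\gamma n}$ whenever all $\|t_i\|_1\le1$ and $\beta(t_i)\le1-\delta$.

This is an XOR lemma for three players. We claim no novelty for it, and give a proof because we need complex phases and arbitrary supports. The path construction and the swap argument come from the work of Bhangale, Braverman, Khot, Liu and Minzer [12,13]. The swap argument is a form of the product test [14]. See [15] for related results on binary games.

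**Proof:** Put $\beta^*(t)=\sup_n\beta(t^{\otimes n})^{1/n}$, which is also the limit. Call $t$ *soft* if $\|t\|_1=\beta^*(t)=1$. Write $t=p\,\omega$, with $p$ a probability and $|\omega|=1$. We show that for soft $t$ the phase $\omega$ is *trivial*, meaning a product of three local phases on the support.

This suffices. It gives $\beta^*<1$ on the compact set of admissible arrays. Since $\beta(t\otimes s)\le\beta(t)\|s\|_1$, binomial expansion bounds $\beta$ of a product of $m$ arrays within $\epsilon$ of $t$ by $(\beta^*(t)+\epsilon)^m$. A finite cover finishes the argument. The same expansion shows that softness passes to any subset of the support, with the same phases and any weights.

The support defines three bipartite graphs, on the pairs $xy$, $yz$ and $xz$.

*Case 1: all three graphs are connected.* We use the following fact twice. Let $T$ be a contraction and let $E$ project onto the vectors whose norm it preserves. If $\|u\|\le1$ and $\|T^{\otimes n}u\|$ is large, then $u$ has a large projection under $E$ applied outside some $o(n)$ coordinates. Indeed, components lying in $1-E$ on $m$ coordinates are damped exponentially in $m$.

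Take $f,g,h$ with $\mathbb E[\omega^{\otimes n}fgh]$ large. We may take $f=\overline{\mathbb E[\omega^{\otimes n}gh\mid x]}$. Draw $(x,y)$ and $(x',y')$ independently given $z$. Let $\nu$ be the law of $(x,x')$, and put $Tu=\mathbb E[\omega\bar\omega'u(x,x')\mid y,y']$. By Cauchy–Schwarz, $\|T^{\otimes n}(f\otimes\bar f)\|$ is large. If $T$ preserves the norm of $u$, then $\omega\bar\omega'u$ is a function of $(y,y')$. Connectivity of the $xy$ graph then makes $u$ constant on the diagonal.

Write $\nu=\epsilon\,\mathrm{diag}(p)+(1-\epsilon)\nu_1$, with $\epsilon$ small and fixed. Sample from this mixture, and let $D$ be the set of coordinates, outside the $o(n)$ exceptional ones, that use the first term. The fact above shows that
$$\mathbb E_D\,\mathbb E_{u,u'}\big|\mathbb E_{x_D}f(x_D,u)\overline{f(x_D,u')}\big|^2$$
is large. The squared term is $\operatorname{tr}(\pi_u\pi_{u'})$, where $\pi_u=|f(\cdot,u)\rangle\langle f(\cdot,u)|$.

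The kernels $\nu,\nu_1$ are connected and aperiodic, because the $xz$ graph is connected. By the fact again, the mean of $\pi_u$ conditioned on some $o(n)$ coordinates has large Hilbert–Schmidt norm. Since $\pi_u\ge0$, so does its unconditioned mean. This mean is the reduced operator $\rho_D$ of the vector $f\in L^2(p)^{\otimes n}$. Thus
$$\mathbb E_D\operatorname{tr}\rho_D^2=\langle ff|(1-2\epsilon)^{\mathsf N}|ff\rangle$$
is large, where $\mathsf N$ counts nonexceptional sites at which the two copies are antisymmetric.

So $f\otimes f$ has large weight on $\mathsf N=o(n)$. Weighted by $R=\bigotimes(1+\eta\,\mathrm{SWAP})$, with $\eta\to0$ slowly, the mean of $\mathsf N$ is $o(n)$. Apply Lemma 6, with $d_i$ the antisymmetric projection of $f\otimes f$ at site $i$. The one-site states of the pinned vectors satisfy $\sum_i(1-\operatorname{tr}\rho_i\tilde\rho_i)=o(n)$. Measuring in the eigenbases of the $\rho_i$ thus gives the top eigenvector at all but $o(n)$ sites on average. Hence $f$ has a large inner product with a product $\bigotimes f_i$ of unit vectors.

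By our choice of $f$, $\mathbb E[\omega^{\otimes n}(\bigotimes f_i)gh]$ is large. So $\prod\mathbb E|f_i|$ is large, and $|f_i|\to1$ for all but $o(n)$ indices. The product of the norms of the forms $(g,h)\mapsto\mathbb E[\omega f_igh]$ on $L^2\times L^2$ is also large, and each norm is at most $\|f_i\|_\infty=O(1)$. In the limit we obtain $|f_0|=1$ and unit vectors $g_0,h_0$ with $\omega f_0g_0=\bar h_0$ on the support. Connectivity of the $yz$ graph gives $|g_0|=|h_0|=1$, so $\omega$ is trivial.

*Case 2: general support.* Let $G$ be the operator from $L^2(y)$ to $L^2(x)$ defined by $t^{\otimes n}$ and $h$. If $\|G^\dagger\bar f\|$ is large, so is $\langle\bar f,GG^\dagger G(G^\dagger\bar f)\rangle$, and $|G^\dagger\bar f|\le1$. Therefore
$$t^+(x,y,[z_1z_2z_3])=\sum_{x_1,y_1}\frac{t(x,y_1,z_1)\,\overline{t(x_1,y_1,z_2)}\,t(x_1,y,z_3)}{p(x_1)p(y_1)}$$
has $\beta^*=1$. The moduli of all summands add to one, so there is no cancellation. Each three-step path thus yields a triple with phase $\omega_1\bar\omega_2\omega_3$. The old support is included through $z=[zzz]$.

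Repeat this on the three coordinates cyclically, and let $\Sigma_\infty$ be the union of the supports. Its finite subsets are soft. Every component of each of its three graphs is complete bipartite.

It is enough to treat a finite set $\Sigma\subset\Sigma_\infty$ of triples that is connected through shared letters. If $\Sigma$ meets several $xy$ components, it contains triples $(x_0,y_0,z_0)$ and $(x_0',y_0',z_0)$ in different ones. For each $(x',y',z)\in\Sigma$ in the second component, choose $(x_0',y',z_1)\in\Sigma_\infty$. At sufficiently late stages, common to all these triples, the path construction produces
$$(x_0,[y_0y_0'y'],z_1)\quad\text{and then}\quad([x_0x_0'x'],[y_0y_0'y'],z).$$
The last triple has phase $\omega_0\bar\omega_0'\,\omega(x',y',z)$. This substitution of letters moves the second component into the first and preserves phases up to a local factor. It fixes $z$, so it leaves the $xz$ and $yz$ components unchanged.

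Repeating, we map $\Sigma$ into a single component of each graph. Adding a triple for every pair of its letters of different kinds gives a soft set to which Case 1 applies. Triviality pulls back to $\Sigma$. ∎

## III. Tripartite pure-state entanglement

**Theorem 1:** Every tripartite pure state $\psi$ is asymptotically equivalent to exactly one finite combination
$$c(\psi)=\sum_{\theta\in\mathcal G}c_\theta(\psi)\,\theta,\qquad c_\theta(\psi)\ge0 .$$
It is obtained by applying Lemma 1 in any order, and $c(\psi\otimes\phi)=c(\psi)+c(\phi)$. The following are equivalent:

1. $c(\psi)=c(\phi)$.
2. $\psi\approx\phi$.
3. The states have equal marginal entropies, and $\psi\otimes\Upsilon\leadsto\phi\otimes\Upsilon$ for some pure state $\Upsilon$.

**Corollary 1:** A set reversibly generates all tripartite pure states, each from finitely many members, if and only if for each $\theta\in\mathcal G$ it contains a state $\psi$ with $c(\psi)$ a positive multiple of $\theta$. In particular, $\mathcal G$ is an MREGS from which no member can be omitted.

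**Corollary 2:** Two three-qubit pure states are asymptotically equivalent if and only if they are locally unitarily equivalent.

The proofs follow in Section III B.

### A. The structure of good operators

Call a contraction $X$ between Alice's spaces in $\Psi$ and $\Phi$ a *wiring* if it has the following properties.

- Both spaces factor as $\bigotimes_eA_e$ times a remainder. Each *wire* $A_e$ has dimension at least two and is a tensor factor of one site of $\Psi$ and one site of $\Phi$.
- At all but $o(n)$ irreducible sites, Alice's space consists entirely of wires and her marginal is $\bigotimes\rho_e$. Each $\rho_e$ is the same at both ends of its wire.
- In a product basis of the wires, $X=\sum_\ell|\ell\rangle\langle\ell|\otimes X_\ell$.

**Lemma 8:** Let $\Psi,\Phi$ be blocks of irreducible states and EPR pairs, with $\langle\Phi|X\otimes Y\otimes Z|\Psi\rangle$ large. Then $X$ can be replaced by a wiring, with the same $Y,Z$, so that the overlap remains large.

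**Proof:** Replace $X$ by the effective operator (2) of $Y\otimes Z$. Put $x=\rho'^{1/4}X\rho^{1/4}$, a Hilbert–Schmidt vector of norm at most one on the sites of both blocks.

*Step 1: a variance bound.* Let $\sigma,\sigma'$ be the tensor products over sites of the states $\sigma_k$ of Lemma 5. For fixed $k$, heredity gives a contraction $\tilde X$ such that $\|\sigma'^{1/2}U\sigma^{1/2}\|_1$ is large, where $U=X\otimes\tilde X$. By Hölder's inequality,
$$f(z)=\|\sigma'^{(1-z)/2}U\sigma^{z/2}\|_2^2 \tag{3}$$
is large at $z=1/2$ and at most one on $[0,1]$.

Let $k\to\infty$ through values along which the spaces $V_k$ converge for every kind of site. Let it grow so slowly that $f(1/2)\ge e^{-\epsilon n}$, with $\epsilon\to0$ and $\epsilon^{1/4}\|M_k^+\|\to0$. Here $M_k^+$ is the pseudoinverse.

The function $g=\ln f$ is convex, so $-2\epsilon n\le g\le0$ on $[0,1]$, and $|g'|\le8\epsilon n$ on $[1/4,3/4]$. Thus $g''(z)\le16\sqrt\epsilon\,n$ at some $z$ within $\sqrt\epsilon$ of $1/2$. Write $\varrho=\rho\otimes\bar\rho$, define $\tilde x$ from $\tilde X$ as $x$ was defined from $X$, and put
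$$d=(x\otimes\tilde x)\,\varrho^{-1/4}(\ln\sigma)\varrho^{1/4}-\varrho'^{1/4}(\ln\sigma')\varrho'^{-1/4}(x\otimes\tilde x)-g'(z)\,x\otimes\tilde x .$$
Let $R$ multiply on the right by $\varrho^{-1/4}\sigma^z\varrho^{-1/4}$ and on the left by $\varrho'^{-1/4}\sigma'^{1-z}\varrho'^{-1/4}$. Then $\langle R\rangle=f(z)$ and $\langle d|R|d\rangle=g''(z)f(z)$. The factors of $R$ tend to $1$, so Lemma 6 applies.

Let $y,\tilde y$ be the normalized pinned vectors. From now on $i$ and $j$ index the unpinned sites of $\Psi$ and $\Phi$. For sums of centered one-site operators $a\in\bigoplus\mathfrak h_i$ and $a'\in\bigoplus\mathfrak h'_j$, define
$$v(a)=y\,\Delta^{-1/4}(a),\qquad w(a')=\Delta'^{1/4}(a')\,y,$$
and define $\tilde v,\tilde w$ likewise. Regard the pinned $d$ as a matrix between the two tensor factors. The one-party terms and the terms at pinned sites contribute rank $o(n)$. With $M,M'$ the direct sums of the $M_k$, we obtain
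$$vM\tilde v^T-wM'\tilde w^T=B+E,\qquad\operatorname{rank}B=o(n),\quad\|E\|_2^2\le32\sqrt\epsilon\,n. \tag{4}$$

*Step 2: matching one-site operators.* On each site fix a POVM whose elements form a basis of the operators. Every one-site operator $b$ then has a unique unbiased estimator $\hat b$. Let $\xi$ and $\xi^0$ be the outcome strings in the states $y^\dagger y$ and $\rho$. For any effect $0\le O\le1$,
$$\operatorname{tr}(x^\dagger xO)\le\|\rho^{1/4}O\rho^{1/4}\|_2\le(\operatorname{tr}\rho O)^{1/2}.$$
Hence $\Pr(\xi\in\mathcal E)\le2^{o(n)}\Pr(\xi^0\in\mathcal E)^{1/2}$ for every event $\mathcal E$. Applied to the level sets of the likelihood ratio, this shows that the relative entropy is $o(n)$.

Marton's inequality [16] says that a law of relative entropy $D$ from a product law on $m$ sites can be coupled to it with mean Hamming distance at most $\sqrt{mD/2}$. So there is a coupling with
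$$\mathbb E\,d_H(\xi,\xi^0)=o(n). \tag{5}$$
The same holds for $yy^\dagger$ and for both marginals of $\tilde y$.

The entries of $v^\dagger v$ between different sites are second moments of estimators. The vector of these estimators has squared length $O(n)$, and it changes by $o(n)$ in mean square under (5). Its second-moment matrix therefore changes by $o(n)$ in trace norm. The one-site blocks also change by $o(n)$ in total. In the product state the Gram matrix is the identity, so $\|v^\dagger v-1\|_1=o(n)$.

Write $\doteq$ for equality up to $o(\sqrt n)$ in Hilbert–Schmidt norm. Enlarging the target space if needed, polar decomposition gives isometries $v_0\doteq v$ and $w_0\doteq w$. Also, $\tilde v$ has only $o(n)$ singular values below $1/2$.

Multiply (4) on the right by the corresponding partial inverse of $\tilde v^T$, and then by $M^+$. This shows that $v$ maps $\operatorname{ran}M$, up to $\doteq$, into $w(\operatorname{ran}M')$ enlarged by $o(n)$ dimensions. The reverse statement holds too. Let $P,P'$ project onto the direct sums of the limit spaces $V$. It follows that
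$$v_0Pv_0^\dagger\doteq w_0P'w_0^\dagger. \tag{6}$$

*Step 3: extending the match to $\mathcal V$.* Bounded sequences of matrices, modulo $\doteq$ along an ultrafilter, form a von Neumann algebra with finite trace $\tau=\lim\operatorname{tr}/n$. We compute there. Put
$$\Gamma=w_0^\dagger v_0,\qquad G=\Delta'^{-1/4}\Gamma\Delta^{1/4},\qquad\Gamma_\zeta=\Delta'^{\zeta}G\Delta^{-\zeta}.$$
Up to $o(n)$ in trace norm, $G$ is the matrix of the form $\operatorname{tr}(y^\dagger b'^\dagger yb)$, which is real for Hermitian $b,b'$. So $JGJ=G$. Both $\Gamma_{1/4}=\Gamma$ and $\Gamma_{-1/4}=J\Gamma J$ are contractions. By the three-lines theorem, so is $\Gamma_\zeta$ for $|\operatorname{Re}\zeta|\le1/4$.

By (6), $\Gamma$ maps $P$ isometrically onto $P'$. Applying $G$ to $\Delta^{-1/4}P$ and $G^\dagger$ to $\Delta'^{1/4}P'$ gives
$$\tau(\Delta'^{-1/2}P')\le\tau(\Delta^{-1/2}P),\qquad\tau(\Delta^{1/2}P)\le\tau(\Delta'^{1/2}P').$$
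Since $P,P'$ commute with $J$, reversing the exponents does not change these traces. Both inequalities are therefore equalities.

Put $b=\Delta^{-1/4}P$. The analytic function $\tau((Gb)^\dagger\Gamma_\zeta b)$ now attains its maximal modulus $\tau(b^\dagger b)$ at $\zeta=0$, so it is constant. Hence $G\Delta^{it}b=\Delta'^{it}Gb$ for real $t$. Thus $G$ maps $\mathcal V=\bigoplus\mathcal V_i$ isometrically onto $\mathcal V'=\bigoplus\mathcal V'_j$, intertwines $\Delta$ with $\Delta'$ there, and agrees there with $\Gamma$.

Compress $\Gamma$ to these spaces and average it over the modular groups and $J$. We obtain contractions $L:\mathcal V\to\mathcal V'$ that exactly intertwine $\Delta$ and $J$, with
$$L^\dagger L\doteq1,\qquad LL^\dagger\doteq1,\qquad v|_{\mathcal V}\doteq wL,\qquad w|_{\mathcal V'}\doteq vL^\dagger. \tag{7}$$

*Step 4: $L$ preserves distributions.* "Most sites" will mean all but $o(n)$, with errors uniformly $o(1)$. Pad Alice's two spaces to equal dimension and identify them by the polar decomposition of $y$, so that $y\ge0$.

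For most $i$, take a unit $a\in\mathcal V_i$ with $\Delta a=\lambda a$, and put $b=La$ and $\mu=\lambda^{-1/2}$. Applying (7) to $a$ and $a^\dagger$ shows that $by-\mu ya$ and $yb-\mu^{-1}ay$ are $o(1)$ in Hilbert–Schmidt norm. So is their combination $(b-a)y+\mu y(b-a)$. In an eigenbasis of $y$ these two terms cannot cancel. By linearity, for bounded $a\in\mathcal V_i$,
$$(La-a)y=o(1),\qquad ay=y\,\Delta^{-1/2}(a)+o(1). \tag{8}$$

Let $a$ now be Hermitian and $b=La$. By (8), $e^{iua}y=yH+o(1)$ with $H$ bounded, uniformly for bounded $u$. In the derivative of $\langle y,e^{i(t-u)b}e^{iua}y\rangle$ with respect to $u$, the term with $yH$ is small by (8). The error term is small because $\|by\|_2=O(1)$. So $a$ and $b$ have asymptotically the same characteristic function in the state $y^2$.

We may also replace $y^2$ by the product states. For $a$ this follows from (5). For $b=\sum_jb_j$, the estimator of $e^{itb}$ is
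$$\prod_je^{it\hat b_j(\xi_j)}\big(1+O(\|b_j\|^2)\big).$$
Under the coupling (5) for $\Phi$, it changes by at most a constant, depending on $t$, times
$$\Big|\sum_j\big(\hat b_j(\xi_j)-\hat b_j(\xi_j^0)\big)\Big|+\sum_{j:\,\xi_j\ne\xi_j^0}\|b_j\|^2 .$$
Take one unit $a$ at each site $i$. Since $L$ is a contraction, the squares of the first terms, and the second terms, sum over $i$ to $O(d_H)$. Both are therefore negligible for most $i$.

All moments of $b$ in $\rho'$ are bounded, since the $b_j$ are independent and centered with $\sum\|b_j\|^2=O(1)$. So for most $i$, each fixed cumulant of $La$ in $\rho'$ equals that of $a$ in $\rho$ up to $o(1)$. The same holds with the blocks exchanged.

*Step 5: $L$ respects sites.* The idea is that of the Darmois–Skitovich theorem and of Harrison's unique decomposition of forms of higher degree [17]. Let $\kappa_m$ be the symmetric tensor of $m$th cumulants on the Hermitian part of $\mathcal V$. It is a direct sum over sites.

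By Step 4 and polarization, $\langle L^{\otimes m}\kappa_m,\kappa_m'\rangle$ is within $o(n)$ of both $\|\kappa_m\|^2$ and $\|\kappa'_m\|^2$. Exceptional sites contribute $O(1)$ each. Hence $L^{\otimes m}\kappa_m\doteq\kappa'_m$.

Let $Q'$ be the sum, over $3\le m\le m_0$, of the contractions of $\kappa'_m$ with itself on all indices but one. A nonconstant variable with finitely many values is not Gaussian. So for a suitable fixed $m_0$, the block-diagonal matrix $Q'$ has a bounded inverse.

Let $\Pi_i,\Pi'_j$ project onto $\mathcal V_i,\mathcal V'_j$, and let $s=\sum\pm\Pi_i$. The operator $s$ has the same effect on the first index of $\kappa_m$ as on the second. So $s'=LsL^\dagger$ has this property for $\kappa'_m$, up to $\doteq$. Contract this relation with $\kappa'_m$ on all indices but the first. When $s'$ acts on the second index, the third index forces the result to be block diagonal. Thus $s'Q'$, and hence $s'$, is block diagonal up to $\doteq$. Averaging over the signs gives
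$$\sum_i\Big\|L\Pi_iL^\dagger-\sum_j\Pi'_jL\Pi_iL^\dagger\Pi'_j\Big\|_2^2=o(n). \tag{9}$$

Join $i$ to $j$ by an edge if $L_{ji}=\Pi'_jL\Pi_i$ has norm above $1/2$. This graph has bounded degree. By (7) and (9), at most sites the blocks on edges are close to partial isometries, and the remaining blocks are negligible in total. Delete those remaining blocks; (7) and (8) still hold.

Along any sequence of such sites, pass to a limit. Then $\mathcal V_i=\bigoplus_e\mathcal U_e$, with one $J$- and $\Delta$-invariant summand for each edge. By (8), words in elements of the $\mathcal U_e$ have the same limiting expectations as words in their images. By (5), for most $i$ the neighboring sites are asymptotically in their product state. The states are faithful, so we obtain a state-preserving $*$-isomorphism $N_i\cong\bigotimes_eN'_e$, where $N'_e$ is generated by the image of $\mathcal U_e$. In particular, the algebras $N_e$ generated by the $\mathcal U_e$ commute and are independent.

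Each kind of site has only finitely many such decompositions. Indeed, each splits the cumulant tensors, and the argument preceding (9), now without errors, shows that the projectors of any two such splittings commute. By compactness we may therefore assign an exact decomposition to most sites of both blocks. To all but $o(n)$ edges we may assign an exact state-preserving isomorphism $N_e\to N'_e$, within $o(1)$ of $L_{ji}$ on $\mathcal U_e$.

By Lemma 5, $N_i$ acts without multiplicity and contains $\rho_i$. So Alice's space at the site is $\bigotimes A_e$, with $N_e$ acting without multiplicity on $A_e$, and $\rho_i=\bigotimes\rho_e$. Each edge isomorphism is implemented by a unitary preserving $\rho_e$. We use it to identify the two ends of the wire.

*Step 6: projection.* By (7), on most edges $ay=y\Delta^{-1/2}(a)+o(1)$ for bounded $a\in\mathcal U_e$, now with the wire identification. The exact solutions on $A_e$ form the space $W_e=\rho_e^{1/2}Z_e$, where $Z_e$ is the center of $N_e$. There are finitely many kinds of wire, so the projection of $y$ off $W_e$ is uniformly $o(1)$.

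The tests $W_e$ commute, and $y$ fails $o(n)$ of them on average. There are only $2^{o(n)}$ failure sets of size $o(n)$. So after discarding some $o(n)$ wires, the joint projection $\mathcal P$ onto the remaining $W_e$ has $\|\mathcal Py\|$ large. It commutes with the pinning, so $\|\mathcal Px\|$ is large too.

On $X$, this projection acts as the product of the $\rho_e$-preserving conditional expectations onto the $Z_e$. The result is a contraction, and it is a wiring. Since $X$ is the effective operator, its overlap is $\|\mathcal Px\|^2$ by (2). ∎

### B. Uniqueness and completeness of the coefficients

**Proof of Theorem 1:** We first show that if $r,r'$ are combinations of members of $\mathcal G$ with equal marginal entropies and $r\leadsto r'$, then $r=r'$.

*Common terms.* Write $r=r_0+u$ and $r'=r'_0+u$, with $r_0,r'_0$ of disjoint support. Run the protocol a slowly growing number of times, reusing $u$ and supplying the $o(n)$ shortfall each time. Then $u$ becomes a negligible part of the blocks, so $r_0\leadsto r'_0$. We may thus assume disjoint supports and must show that $r=r'=0$. Lemma 2 gives blocks $\Psi,\Phi$ with a large overlap, containing only states in the respective supports.

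*GHZ states.* For fixed $k$, the quantity $f(1/2)$ in (3) is large; this used only heredity. Split $\sigma^{1/2}$ and $\sigma'^{1/2}$ into their $\delta$-typical parts and remainders of exponentially small Hilbert–Schmidt norm. The typical parts contribute at most $2^{-|S(\sigma)-S(\sigma')|/2+\delta n}$. Hence $S(\sigma)-S(\sigma')=o(n)$. Letting $k\to\infty$ and using Lemma 5,
$$2S_A(r)-r_{\rm GHZ}=2S_A(r')-r'_{\rm GHZ}.$$
The GHZ coefficients are equal, and therefore zero.

*EPR pairs.* Apply Lemma 8 to each party in turn, so that $X,Y,Z$ are all wirings. A wire has the same entropy at both ends. So the irreducible states contribute equally to each marginal entropy of $r$ and $r'$, and the EPR pairs must do so too. The three entropies determine the three EPR coefficients. These are therefore equal, and zero.

*Irreducible states.* The unwired factors now have dimension $2^{o(n)}$. Expand them in product bases and keep the best term. The three operators become diagonal contractions on the wires, and the overlap is still large. Call two sites neighbors if a wire of any party joins them. Degrees are bounded.

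Let $I$ be a set of fully wired sites of $\Psi$, no two with a common neighbor. Expand the overlap over the basis labels of all wires not ending in $I$. By Cauchy–Schwarz, some value of these labels leaves a large normalized overlap between $\bigotimes_{i\in I}\theta_i$ and $\bigotimes_{i\in I}\chi_i$. Here each $\chi_i$ is a product over the neighbors of $i$. Since the operators are diagonal,
$$\beta\Big(\bigotimes_{i\in I}t_i\Big)\ \text{is large},\qquad t_i(x,y,z)=\overline{\chi_i(x,y,z)}\,\theta_i(x,y,z). \tag{10}$$
We have $\|t_i\|_1\le1$, and $\beta(t_i)$ is at most the best overlap of $\theta_i$ with $\chi_i$ under local unitaries.

Suppose $i$ has two or more neighbors. An overlap of one would factor $\theta_i$ nontrivially, and both factors would be entangled because the marginals have full rank. By irreducibility and compactness, $\beta(t_i)\le1-\delta$ for a fixed $\delta>0$. If a positive fraction of sites had several neighbors, we could choose $I$ among them of size proportional to $n$, and (10) would contradict Lemma 7. The same argument applies to $\Phi$.

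So all but $o(n)$ sites lie in isolated pairs of fully wired sites. For such a pair, $\chi_i$ is the state at the partner site. Because the supports are disjoint, it is a different member of $\mathcal G$ from $\theta_i$, and again $\beta(t_i)\le1-\delta$. By Lemma 7 there are only $o(n)$ such pairs. Hence $r=r'=0$.

Lemma 1 gives the existence of $c(\psi)$ and preserves marginal entropies. What we have just proved gives uniqueness, and hence additivity. Clearly (1) implies (2). Asymptotically equivalent states have equal entropies [1], so (2) implies (3). Finally, (3) gives $c(\psi)+c(\Upsilon)=c(\phi)+c(\Upsilon)$, which is (1). ∎

**Proof of the corollaries:** A nonnegative combination of coefficient vectors equals $\theta$ only if every nonzero term is a multiple of $\theta$. This gives Corollary 1.

A three-qubit state cannot have the form in Lemma 1(a), since two entangled factors share a party. In form (b) it is $\sqrt p|000\rangle+\sqrt{1-p}|111\rangle$, and in form (c) it is a two-qubit state with a bystander. In these cases its only coefficient is the binary entropy of its Schmidt weights, which determines them. Every other entangled three-qubit state is itself a member of $\mathcal G$. This gives Corollary 2. ∎

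## IV. Discussion and Open problems

For three parties, the reductions of Lemma 1 account for all asymptotic reversibility among pure states. Each state has finitely many nonzero entanglement coefficients, and they can be read off from a single copy. The states studied in [5,6] are irreducible, so their count of generators at vanishing error follows from linear independence in Theorem 1.

The theorem also shows that the three asymptotic equivalences of [1] coincide for three parties: ordinary, with sublinear quantum communication, and with a pure catalyst. Our converse uses only the product form of the Kraus operators, so separable operations give the same classes.

The argument does not extend as it stands to four parties. In the state $\sum_{a,b\in\mathbb F_3}|a\rangle|b\rangle|a+b\rangle|a+2b\rangle$ every two parties are uncorrelated. Its $n$th power is invariant under any invertible linear map applied by all four parties, so its symmetries mix sites freely. A classification for more parties must accommodate such states.

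Our proof also uses compactness and gives no numerical bound on the loss in converting one irreducible state into another. Finding the optimal irreversible rates remains open.

## References

[1] C. H. Bennett, S. Popescu, D. Rohrlich, J. A. Smolin and A. V. Thapliyal, Phys. Rev. A **63**, 012307 (2000), quant-ph/9908073.

[2] C. H. Bennett, H. J. Bernstein, S. Popescu and B. Schumacher, Phys. Rev. A **53**, 2046 (1996).

[3] N. Linden, S. Popescu, B. Schumacher and M. Westmoreland, Quantum Inf. Process. **4**, 241 (2005).

[4] A. Acín, G. Vidal and J. I. Cirac, Quantum Inf. Comput. **3**, 55 (2003).

[5] J. Gu, C. Wang and X. Qiu, "No Finite Reversible Entanglement-Generating Set for Three-Qubit Pure States," arXiv:2612.22293.

[6] S. Douglas and N. Mghirbi, "Pure three-qubit entanglement already needs infinitely many currencies," arXiv:2612.23769.

[7] P. Vrana, IEEE Trans. Inf. Theory **68**, 3208 (2022).

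[8] G. Vidal, W. Dür and J. I. Cirac, "Reversible combination of inequivalent kinds of multipartite entanglement," quant-ph/0004009.

[9] M. Koashi and N. Imoto, Phys. Rev. A **66**, 022318 (2002).

[10] G. Lindblad, Lett. Math. Phys. **47**, 189 (1999).

[11] F. G. S. L. Brandão and A. W. Harrow, Commun. Math. Phys. **342**, 47 (2016).

[12] A. Bhangale, S. Khot and D. Minzer, "On Approximability of Satisfiable k-CSPs: IV," arXiv:2307.16248; A. Bhangale, M. Braverman, S. Khot, Y. P. Liu and D. Minzer, "Parallel Repetition for 3-Player XOR Games," arXiv:2408.09352.

[13] A. Bhangale, S. Khot, Y. P. Liu and D. Minzer, "On Approximability of Satisfiable k-CSPs: VI," arXiv:2411.15133.

[14] A. W. Harrow and A. Montanaro, J. ACM **60**, 3 (2013).

[15] "Exponential decay of the entangled bias of three-player XOR games," arXiv:2612.50019, and the work of M. Braverman and D. Minzer discussed there.

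[16] K. Marton, IEEE Trans. Inf. Theory **32**, 445 (1986).

[17] D. K. Harrison, J. Algebra **35**, 123 (1975).
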